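# Approximating the Santa Claus Problem within $m^\epsilon$ in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The Santa Claus problem asks for an allocation of $n$ indivisible items to $m$ agents that maximizes the smallest value received by an agent. An $n^\epsilon$ approximation has been known since 2009. In terms of the number of agents, however, polynomial-time guarantees have stayed at $\sqrt m$, the integrality gap of the configuration LP, even for additive valuations.

We give an $O(m^\epsilon)$ approximation in time $n^{O(1/\epsilon)}$ for every fixed $\epsilon>0$. The algorithm is deterministic and combinatorial, and it handles monotone submodular valuations given by value oracles. More precisely, suppose that some optimal allocation gives more than one item to at most $k$ agents. For every integer $\ell\ge1$, we obtain the ratio $O(\log^2k+k^{1/\ell})$ in time $n^{O(\ell)}$.

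Our starting point is the recursive greedy method with an exponential load potential that Kamali and Seyed-Javadi introduced for directed telephone multicast.

## 1 Introduction

Max-min allocation, also called the *Santa Claus problem*, is a central problem in fair division and approximation algorithms [BD05, BS06]. The input consists of $m\ge2$ agents, a set $J$ of $n\ge m$ items, and a valuation $v_i:2^J\to\mathbb Q_{\ge0}$ for every agent $i$. An *allocation* gives disjoint sets of items to the agents, and its *value* is the least value that an agent has for its own set. We write $\mathrm{OPT}$ for the largest value of an allocation.

Throughout, the valuations are monotone and submodular, satisfy $v_i(\emptyset)=0$, and are accessed by value queries. Additive valuations are the classical special case.

Approximating the problem within a factor below $2$ is NP-hard [BD05]. For additive valuations, Asadpour and Saberi [AS10] obtained the ratio $\widetilde O(\sqrt m)$ in 2007. Chakrabarty, Chuzhoy and Khanna [CCK09] then obtained $\widetilde O(n^\epsilon)$ in polynomial time. That bound gives no guarantee in terms of $m$, since the items may far outnumber the agents. They also obtained $O(m^\epsilon)$, but only in quasi-polynomial time [CCK09, Theorem 5].

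The best polynomial-time ratio in terms of $m$ is currently $O(\sqrt m)$, due to Chen, Feng, Hu, Li and Zhang [CFH+26]. It matches the integrality gap of the configuration LP [BS06]. Whether a polynomial-time algorithm can achieve an exponent below $1/2$ has remained open, even for additive valuations.

We show that every positive exponent is achievable, for all monotone submodular valuations.

### 1.1 Our results

Let $\mathrm{OPT}_k$ be the largest value of an allocation in which at most $k$ agents receive more than one item. Items may be left unallocated. In particular, $\mathrm{OPT}_m=\mathrm{OPT}$. Our algorithm, EvictGreedy, competes with $\mathrm{OPT}_k$ within a factor that depends only on $k$.

**Theorem 1.1.** *For all integers $\ell\ge1$ and $2\le k\le m$, the deterministic algorithm EvictGreedy runs in time $n^{O(\ell)}$. It returns an allocation in which every agent receives either a single item of value*
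$$\Omega\!\left(\frac{\mathrm{OPT}_k}{\log^2k+k^{1/\ell}}\right)$$
*or a set of items of value $\Omega(\mathrm{OPT}_k/\log k)$. The constants are absolute.*

Running times suppress a polynomial in the bit length of the oracle's answers. The algorithm uses only value queries and bipartite matching.

**Corollary 1.2.** *The Santa Claus problem with monotone submodular valuations admits the following deterministic guarantees, for every fixed $\epsilon\in(0,1]$.*

- *(a) An $O(m^\epsilon)$ approximation in time $n^{O(1/\epsilon)}$.*
- *(b) An $O(k^\epsilon)$ approximation in time $n^{O(1/\epsilon)}$, where $k\ge2$ is least with $\mathrm{OPT}_k=\mathrm{OPT}$. The algorithm need not know $k$.*
- *(c) An $O(\log^2m)$ approximation in time $n^{O(\log m/\log\log m)}$.*
- *(d) An $O(\log m)$ approximation in time $n^{O(1/\epsilon)}$, provided that no single item has a value strictly between $\mathrm{OPT}/m^\epsilon$ and $\mathrm{OPT}/\log_2 m$ for any agent.*

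Part (a) answers the question above. Part (b) shows that agents who need only one item do not affect the ratio, however many of them there are. Table 1 compares these bounds with earlier ones.

| Setting | This paper | Previously |
|---|---|---|
| Polynomial time, additive | $O(m^\epsilon)$, and even $O(k^\epsilon)$ | $O(\sqrt m)$ [CFH+26]; $\widetilde O(n^\epsilon)$ [CCK09] |
| Polynomial time, submodular | $O(m^\epsilon)$, and even $O(k^\epsilon)$ | $O(\sqrt m)$ [CFH+26]; $n^\epsilon$ [BMR25] |
| Quasi-polynomial time | $O(\log^2 m)$ | $\mathrm{polylog}(n)$ [CCK09, BMR25, BLR26] |

*Table 1. There are $m$ agents and $n$ items, and $k\le m$ is as in Corollary 1.2(b).*

**Limitations.** For fixed $\ell$, our ratio is still polynomial in $k$. The constants are large and have not been optimized. Submodularity cannot simply be dropped: for XOS valuations, the ratio $m^{1-\epsilon}$ requires exponentially many value queries [BBKS20].

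**Organization.** Section 2 outlines the argument. Section 3 sets up states and an exchange lemma. Section 4 presents the algorithm and the structure against which it is compared, and Section 5 lists open problems. Appendix A proves the exchange lemma. Appendix B contains the analysis and the proofs of Theorem 1.1 and Corollary 1.2.

### 1.2 Related work

**Ratios in terms of the agents.** Saha and Srinivasan [SS18] sharpened the logarithmic factors in the bound of [AS10]. Khot and Ponnuswami [KP07] gave the ratio $2m-1$ for subadditive valuations. The $O(\sqrt m)$ bound of [CFH+26] covers submodular valuations with value queries, and also subadditive valuations with demand queries. That paper uses the letters $m$ and $n$ in the opposite way.

**Ratios in terms of the items.** The algorithm of [CCK09] repeatedly solves a layered augmentation problem by rounding a linear program of size $n^{O(1/\epsilon)}$. Bamas, Morell and Rohwedder [BMR25] extended this approach to submodular valuations. Bamas, Li and Rohwedder [BLR26] recovered the additive result from a general rounding framework.

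We use two ideas from this line of work. One is to progress in phases, in each of which a few satisfied agents are given up [CCK09, BMR25]. The other is to make a tree shallow by discarding the children with the largest subtrees, which appears in the work of Bateni, Charikar and Guruswami [BCG09].

**Special cases.** The restricted assignment case admits constant ratios [Fei08, AKS17]. The max-min degree arborescence problem of [BCG09] admits a $\mathrm{poly}(\log\log n)$ approximation in quasi-polynomial time [BR23].

**Recursive greedy with a load potential.** Recursive greedy algorithms were developed for directed and group Steiner trees [CCC+99, CEK06], and exponential potentials for online load balancing [AAF+97]. Kamali and Seyed-Javadi [KS26] combined the two to improve the ratio for directed telephone multicast with $k$ terminals from $\widetilde O(\sqrt k)$ to $O(k^\epsilon)$. They do not consider allocation problems.

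The scheme of our recursive analysis is theirs. A candidate is scored by its increase of the potential per unit of progress, and it is compared with a shallow optimal solution priced at the current loads. The change of prices during a recursive call is then absorbed into the bound being proved.

## 2 Technical overview

**Allocations as trees.** Scale the target value to $1$. As usual [BS06], call an item *big* for an agent if it is valuable enough to satisfy that agent alone, and *small* otherwise. *Heavy* agents are matched to big items, and *light* agents hold bundles of small items.

Suppose that an agent wants to add an item to its bundle. After the heavy agents are rematched along an alternating path, one of three things happens:

- an unused item is consumed;
- a light agent loses an item; or
- a heavy agent loses its big item and must build a bundle of its own.

The third case leads to a recursion tree.

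**What the potential measures.** In [KS26], every vertex has a load, and the potential is exponential in these loads. Putting loads on items would make our ratio depend on $n$ or on the lengths of the alternating paths. Instead, we keep the bundles disjoint at all times and let the *load of a light agent* be the value taken away from it. Rematching heavy agents is free.

The potential has one exponential term per light agent. We show that it stays polynomial in $k$, so no light agent loses more than a constant fraction of its bundle.

**A comparison tree that moves.** The analysis of [KS26] fixes one shallow tree in advance. This is not possible here. Every step may change the alternating paths, and with them the agent that a given item displaces.

We therefore compare with a *plan*, which is an unordered set of agents and items to be displaced. A plan survives the steps of the algorithm, and its price grows by at most $O(\log k)$ times the increase of the potential.

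In every iteration, an exchange lemma splits the current plan afresh into disjoint subplans, one for each item of the agent's optimal bundle. Fewer than $k^{1/\ell}+1$ subplans are large, and their items are small, so we can ignore them. Each remaining subplan is smaller by a factor $k^{1/\ell}$, which bounds the recursion depth by $\ell$.

**The top level.** A recursive call needs only a $\Theta(1/\log k)$ fraction of an optimal bundle. It therefore pays only that fraction of the price of its plan, which offsets the growth of prices.

An unsatisfied agent that needs a big item has no such discount. We let it seize one item without charge, and we dissolve any bundle that suffers two seizures in the same phase. Each phase reduces the number of unsatisfied agents by a constant factor and at most doubles the potential, after a shift by $2k$.

## 3 Preliminaries

We write $v_i(j)=v_i(\{j\})$ and $v_i(j\mid T)=v_i(T\cup\{j\})-v_i(T)$. For a function $w$ on items, $w(S)$ denotes its sum over $S$.

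**Parameters.** Set
$$\kappa=4\lceil\log_2(2k)\rceil,\qquad \beta=\frac1{64\kappa},\qquad \lambda=256\kappa^2,\qquad \Lambda=2\beta\lambda=8\kappa,$$
$$\rho=\lceil k^{1/\ell}\rceil,\qquad \delta=\frac1{\max\{\lambda,4\rho\}}.$$
We will use the relations
$$8\beta\Lambda=1,\qquad \lambda\delta\le1,\qquad \rho\delta\le\tfrac14,\qquad \delta\le\beta\le\tfrac18,\qquad \kappa\delta\le\frac\kappa\lambda=\frac\beta4. \tag{1}$$

**The comparison allocation.** The algorithm tries several guesses $\theta>0$. For each guess, it divides all valuations by $\theta$. An item $j$ is then *big* for agent $i$ if $v_i(j)\ge\delta$, and *small* for $i$ otherwise. A *matching* of a set of agents gives them distinct items, each of which is big for its recipient.

A guess is *correct* if $\theta\le\mathrm{OPT}_k$. For a correct guess, fix an allocation that attains $\mathrm{OPT}_k$, and let $A^*$ be the set of agents that receive no big item in it. Each of these agents receives more than one item, so $|A^*|\le k$.

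For $i\in A^*$, let $O_i$ be the set that $i$ receives. Then $v_i(O_i)\ge1$, and all items of $O_i$ are small for $i$. For $i\notin A^*$, let $O_i$ consist of one big item that $i$ receives. The sets $O_i$ are pairwise disjoint. They are used only in the analysis.

**States.** A *state* declares every agent to be *heavy*, *light* or *idle*. We denote the set of heavy agents by $H$. Every light agent $a$ has a *bundle* $S_a$ of items that are small for it. The bundles are pairwise disjoint. Their union is denoted by $W$, and its items are *held*.

A state is *valid* if $H$ has a matching that avoids $W$. The matching itself is not part of the state. A valid state without idle agents yields an allocation. To *release* a heavy agent is to make it idle.

**Definition 3.1.** In a valid state, a set $X\subseteq H\cup W$ *frees* a set $D$ of items if $D$ is disjoint from $W\setminus X$ and $H\setminus X$ has a matching that avoids $D\cup(W\setminus X)$.

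In words, all of $D$ becomes available once the agents in $X$ are released and the items in $X$ are removed from their bundles.

The next lemma is a form of the strong base orderability of transversal matroids [Bru70]. Appendix A gives a direct proof.

**Lemma 3.2.** *If $X$ frees $D$, then there is an injective partial map $\tau$ from $D$ to $X$ such that $\tau(D')$ frees $D'$ for every $D'\subseteq D$.*

Here $\tau(D')$ is the set of images of those items of $D'$ on which $\tau$ is defined.

## 4 The algorithm for submodular valuations

### 4.1 Weights, loads and the potential

Every light agent $a$ records the set $T_a\supseteq S_a$ of all items that it has taken since it last became light. When $a$ *takes* an item $j$, the item receives the *weight* $w_a(j)=v_a(j\mid T_a)<\delta$ and is added to both $S_a$ and $T_a$. Thus $w_a(T_a)=v_a(T_a)$, and submodularity gives
$$v_a(S)\ge w_a(S)\qquad\text{for every }S\subseteq T_a. \tag{2}$$
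An agent takes items only while $v_a(T_a)<\beta$. Hence $w_a(T_a)<\beta+\delta\le2\beta$ at all times.

Every light agent also has a *penalty* $\phi_a$, which starts at $1$. The *potential* of a state and the *price* of a held item $x\in S_a$ are
$$\Phi=\sum_{a\text{ light}}\phi_a,\qquad \pi(x)=\lambda\,w_a(x)\,\phi_a.$$

A held item $x\in S_a$ can leave its bundle in two ways:

- An *eviction* removes $x$ from $S_a$ and increases $\phi_a$ by $\pi(x)$.
- A *seizure* removes $x$ from $S_a$ and leaves $\phi_a$ unchanged.

The *load* $L_a$ is the total weight evicted from the current bundle of $a$. An eviction of weight $w$ multiplies $\phi_a$ by $1+\lambda w$, which is at least $2^{\lambda w}$ because $\lambda w\le1$. Together with the bound $w_a(S_a)\le2\beta$, this gives
$$2^{\lambda L_a}\le\phi_a,\qquad \pi(S_a)\le\Lambda\phi_a. \tag{3}$$

### 4.2 Plans and their subplans

Fix a correct guess. For a set $X$ of agents and held items, let
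$$O(X)=\bigcup_{a\in X\cap H}O_a,\qquad r(X)=|X\cap H|,\qquad c(X)=\pi(X\cap W).$$
We call $r(X)$ the *size* of $X$ and $c(X)$ its *cost*.

**Definition 4.1.** A *plan* for an agent $i\in A^*\setminus H$ is a set $X\subseteq(H\cap A^*)\cup W$ that frees $O_i\cup O(X)$.

A plan makes room for the optimal bundle of $i$ and for the optimal bundles of all agents that it displaces. The following lemma provides the tree structure for the recursion.

**Lemma 4.2.** *In a valid state, let $X\subseteq(H\cap A^*)\cup W$ free $D_0\cup O(X)$, where $D_0$ is disjoint from $O(X)$. Then there are pairwise disjoint sets $X_j\subseteq X$, for $j\in D_0$, with the following properties.*

- *(a) For every $D_1\subseteq D_0$, the set $Y=\bigcup_{j\in D_1}X_j$ frees $D_1\cup O(Y)$.*
- *(b) For every $j\in D_0$, either $X_j$ is empty, or it is a single held item, or it contains an agent $a$ such that $\{a\}$ frees $\{j\}$.*
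- *(c) In the last case of (b), release $a$. Then either add $j$ to the bundle of a light agent for which it is small, or make heavy an idle agent $u\ne a$ for which $j$ is big. The new state is valid, and in it $X_j\setminus\{a\}$ is a plan for $a$ of size $r(X_j)-1$ and cost $c(X_j)$.*

### 4.3 The algorithm

**The recursive greedy procedure.** The procedure Build gives a bundle to an idle agent $i$. Its parameter $h$ is the remaining recursion depth. All trials are run on copies of the current state.

> **Algorithm 1: Build$(i,h)$**
>
> 1. Make $i$ light, with $S_i=T_i=\emptyset$ and $\phi_i=1$.
> 2. While $v_i(T_i)<\beta$, repeat steps 3–5.
> 3. For every item $j$ that is small for $i$ and has $v_i(j\mid T_i)>0$, run the following trials:
>    - (B1) Let $i$ take $j$.
>    - (B2) For each held item $x$, possibly $x=j$: evict $x$, and let $i$ take $j$.
>    - (B3) If $h\ge1$, for each heavy agent $a$: release $a$, let $i$ take $j$, and call Build$(a,h-1)$.
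> 4. A trial is a *candidate* if $j$ is not held at the moment it is taken, the state just afterwards is valid, and the recursive call, if any, does not fail. If there is no candidate, fail.
> 5. Execute a candidate that minimizes its increase of $\Phi$ divided by the weight given to $j$.

A call that does not fail preserves validity and reduces the number of idle agents by exactly one. Every agent $a$ that it makes light ends with $w_a(T_a)\ge\beta$. The potential never decreases during a call. Evictions may affect any light agent, including one whose own call is still running.

**The main algorithm.** For a fixed guess, we satisfy the idle agents in phases.

> **Algorithm 2: the run for a guess $\theta$**
>
> 1. Compute a matching of as many agents as possible. Make these agents heavy and all others idle. If more than $k$ agents are idle, fail.
> 2. While there is an idle agent, run a *phase*, consisting of steps 3 and 4.
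> 3. Let $q$ be the number of idle agents. Perform $\lceil q/2\rceil$ *rounds*. In each round, run the following trials for every idle agent $u$:
>    - (T1) Make $u$ heavy.
>    - (T2) For each held item $x$: seize $x$, and make $u$ heavy.
>    - (T3) For each heavy agent $a$: release $a$, make $u$ heavy, and call Build$(a,\ell)$.
>    - (T4) Call Build$(u,\ell)$.
>
>    Discard a trial if making $u$ heavy gives an invalid state or if its call fails. Execute a remaining trial with the least increase of $\Phi$. If none remains, fail.
> 4. *Dissolve* every bundle that suffered at least two seizures in this phase. Its items cease to be held, and its agent becomes idle.
> 5. After the last phase, succeed if $v_a(S_a)\ge\beta/2$ for every light agent $a$. Otherwise fail.

EvictGreedy runs Algorithm 2 for every positive guess of the form $\theta=2^tv_i(j)$, where $i$ is an agent, $j$ is an item, and $t$ is an integer with $0\le t\le\log_2n$. It returns the allocation of the successful run with the largest guess. If no run succeeds, it returns an arbitrary allocation.

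Appendix B shows that the run succeeds for every correct guess.

## 5 Open problems

Our recursion branches over all items and agents, although a plan contains fewer than $k$ agents. Can the ratio of Theorem 1.1 be attained in time $f(k,\ell)\cdot n^{O(1)}$ for some function $f$?

A second question concerns constraints on the allocation. Lemma 3.2 provides one map that works for all subsets simultaneously, and general matroids do not have this property. Does Theorem 1.1 remain true when the set of allocated items must be independent in an arbitrary matroid?

## Appendix A. Proof of the exchange lemma

**Lemma 3.2 (restated).** *If $X$ frees $D$, then there is an injective partial map $\tau$ from $D$ to $X$ such that $\tau(D')$ frees $D'$ for every $D'\subseteq D$.*

*Proof.* Let $M$ be a matching of $H$ that avoids $W$. Let $M'$ be a matching of $H\setminus X$ that avoids $D\cup(W\setminus X)$.

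*The paths.* Define a partial map $\sigma$ on items by $\sigma(M(a))=M'(a)$ for $a\in H\setminus X$. This map is injective, and its image is disjoint from $D$. Therefore the sequences $j,\sigma(j),\sigma^2(j),\dots$ for $j\in D$ repeat no item and are pairwise disjoint. Call the sequence that starts at $j$ the *path* of $j$, and let $e(j)$ be its last item. Every other item of the path is matched by $M$, so it is not held.

*The map.* There are three mutually exclusive cases.

- If $e(j)=M(a)$ for some agent $a$, then $a\in X$, because $\sigma$ is undefined at $e(j)$. Put $\tau(j)=a$.
- If $e(j)\in W$, then $e(j)\in X$, because both $D$ and the image of $M'$ avoid $W\setminus X$. Put $\tau(j)=e(j)$.
- Otherwise leave $\tau(j)$ undefined.

The paths are disjoint, so $\tau$ is injective.

*Subsets.* Let $D'\subseteq D$ and $Y=\tau(D')$. If $j\in D'$ is held, its path consists of $j$ alone, and $j\in Y$. Thus $D'$ is disjoint from $W\setminus Y$.

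Now consider the paths of the items of $D'$. Every agent whose $M$-item lies on one of them, other than in the last position, moves to the next item of that path. Every agent whose $M$-item is the last item of one of them belongs to $Y$. The remaining agents of $H$ keep their $M$-items, which lie on none of these paths.

This gives a matching of $H\setminus Y$. It uses no first item of these paths, so it avoids $D'$. Any held item that it uses is the last item of one of the paths, and hence lies in $Y$. ∎

## Appendix B. Analysis of the algorithm

We first prove the splitting lemma. We then bound the increase of the potential in one call of Build, in one round, and in a whole run. The guess is assumed to be correct in Sections B.1–B.3.

### B.1 Splitting a plan

*Proof of Lemma 4.2.* Apply Lemma 3.2 to $X$ and $D=D_0\cup O(X)$, and let $\tau$ be the resulting map. For $j\in D_0$, let $X_j$ be the smallest set that contains $\tau(\{j\})$ and, together with each of its agents $a$, contains $\tau(O_a)$.

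*Disjointness.* An element $x$ belongs to $X_j$ exactly when there is a chain $x_1,\dots,x_t=x$ with $x_1=\tau(j)$ and $x_{s+1}\in\tau(O_{x_s})$ for all $s<t$. The map $\tau$ is injective. The set $D_0$ and the sets $O_a$ for $a\in X\cap H$ are pairwise disjoint.

So the preimage of a chain element lies either in $D_0$, in which case the chain starts there, or in exactly one $O_a$, in which case the preceding element is $a$. Reading the chain backwards from $x$ therefore determines $j$.

*Parts (a) and (b).* By construction, $\tau(D_1\cup O(Y))=Y$. Part (a) follows from Lemma 3.2.

If $\tau(j)$ is undefined, then $X_j$ is empty. If $\tau(j)$ is an item, then $X_j=\{\tau(j)\}$. If it is an agent $a$, then $\{a\}=\tau(\{j\})$ frees $\{j\}$. This proves (b).

*Part (c).* Since $\{a\}$ frees $\{j\}$, the item $j$ is not held, and $H\setminus\{a\}$ has a matching that avoids $W\cup\{j\}$. Both possible new states are therefore valid.

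By (a), the set $O(X_j)$ is disjoint from $W\setminus X_j$, and $H\setminus X_j$ has a matching that avoids
$$\{j\}\cup O(X_j)\cup(W\setminus X_j).$$
Moreover, $j\notin O(X_j)$. If $j$ has become held, this matching shows that $X_j\setminus\{a\}$ frees $O(X_j)$ in the new state. If $u$ has become heavy, the same conclusion follows after matching $u$ to $j$.

As $O(X_j)=O_a\cup O(X_j\setminus\{a\})$, the set $X_j\setminus\{a\}$ is a plan for $a$. No penalty has changed, so its cost is $c(X_j)$. ∎

### B.2 The recursive procedure

The first lemma controls how a plan changes while the algorithm works.

**Lemma B.1.** *Let $X$ be a plan for $i$ just before a call Build$(i,h)$. Consider the start of any iteration of this call, and let $\Delta'$ be the increase of $\Phi$ since just before the call. In the current state, $i$ has a plan of size at most $r(X)$ and cost at most $c(X)+\Lambda\Delta'$. Here $r(X)$ and $c(X)$ are evaluated before the call.*

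*Proof.* Primes refer to the current state. Call a light agent *new* if it became light during the call, and *old* otherwise. In particular, $i$ is new. Old agents take no items during the call, and $H'\subseteq H$.

Let $X'$ consist of:

- the agents of $X\cap H'$;
- the items of $X$ that are still held by old agents; and
- all items currently held by new agents.

Then $H'\setminus X'\subseteq H\setminus X$ and $W'\setminus X'\subseteq W\setminus X$. Also, $O(X')$ is contained in the original set $O(X)$. So a restriction of the matching that witnessed the plan $X$ shows that $X'$ is a plan for $i$. Its size is at most $r(X)$.

The items of an old agent $a$ have total weight at most $2\beta$, so their total price has risen by at most $\Lambda(\phi'_a-\phi_a)$. By (3), the items of a new agent $a$ have total price at most $\Lambda\phi'_a$. These bounds sum to $\Lambda\Delta'$. ∎

The next lemma is the counterpart of the density bound in [KS26].

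**Lemma B.2.** *Suppose that, in a valid state, an idle agent $i\in A^*$ has a plan of size $r<\rho^h$ and cost $c$. Then Build$(i,h)$ does not fail, and it increases $\Phi$ by at most*
$$8\beta c+2(r+1).$$

*Proof.* We use induction on $h\ge0$. Consider an iteration of the call, and let $\Delta'$ be the increase of $\Phi$ so far. Lemma B.1 gives a current plan $X'$ with
$$r(X')\le r,\qquad c(X')\le c+\Lambda\Delta'.$$
Since $i$ is not heavy, $O_i$ is disjoint from $O(X')$. Apply Lemma 4.2 to $X'$ with $D_0=O_i$.

*Discarding the large subplans.* Call $j\in O_i$ *good* if $r(X_j)\le\rho^{h-1}$. The sets $X_j$ are disjoint and their sizes sum to less than $\rho^h$. Hence fewer than $\rho$ items of $O_i$ are not good.

Every item of $O_i$ is small for $i$. By submodularity, the set $G$ of good items satisfies $v_i(G)\ge1-\rho\delta\ge3/4$. Put $w_j=v_i(j\mid T_i)$. Monotonicity and submodularity give
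$$\sum_{j\in G}w_j\ \ge\ v_i(G)-v_i(T_i)\ \ge\ \tfrac34-\beta\ \ge\ \tfrac12. \tag{4}$$

*A candidate for every useful item.* Let $j\in G$ with $w_j>0$. We claim that some candidate for $j$ increases $\Phi$ by at most $c(X_j)+2r(X_j)$. We go through the cases of Lemma 4.2(b).

- If $X_j$ is empty, it frees $\{j\}$ by Lemma 4.2(a). So (B1) is a candidate, with increase $0$.
- If $X_j=\{x\}$ for a held item $x$, then $\{x\}$ frees $\{j\}$. So (B2) for $x$ is a candidate, with increase $\pi(x)=c(X_j)$.
- Otherwise $X_j$ contains an agent $a$ as in Lemma 4.2(b). Then $r\ge1$, so $h\ge1$. Consider (B3) for $a$. By Lemma 4.2(c), its recursive call starts in a valid state in which $a\in A^*$ has a plan of size $r(X_j)-1<\rho^{h-1}$ and cost $c(X_j)$. By induction, this call does not fail, and its increase is at most $8\beta c(X_j)+2r(X_j)$. The claim follows because $8\beta\le1$.

The third case does not occur for $h=0$, so the argument includes the base of the induction.

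*The chosen candidate.* By (4), a candidate exists. The increases of the candidates just described sum to at most $c(X')+2r(X')$, and their weights sum to at least $1/2$. The chosen candidate therefore has an increase per unit of weight of at most
$$2\,(c+\Lambda\Delta'+2r). \tag{5}$$

*Summing over the iterations.* Every iteration has a candidate and adds a new item to $T_i$. So the call ends without failure. Let $\Delta$ be its total increase. In every iteration $\Delta'\le\Delta$, and the weights taken by $i$ sum to at most $2\beta$. Counting also the initial penalty of $i$, we obtain from (5)
$$\Delta\ \le\ 1+4\beta\,(c+\Lambda\Delta+2r).$$
By (1), $4\beta\Lambda=1/2$. Hence
$$\Delta\le2+8\beta c+16\beta r\le8\beta c+2(r+1).\qquad∎$$

### B.3 Rounds and phases

**Lemma B.3.** *Consider a round that starts in a valid state with $q'\ge1$ idle agents. Some trial is not discarded, and the executed trial increases $\Phi$ by at most $(\Phi+2k)/q'$.*

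*Proof.* Let $U$ be the set of idle agents, and put
$$X=(H\cap A^*)\cup W,\qquad D_0=\bigcup_{u\in U}O_u.$$
The set $D_0$ is disjoint from $O(X)$. Matching every $a\in H\setminus A^*$ to the item of $O_a$ shows that $X$ frees $D_0\cup O(X)$. By (3), $c(X)\le\Lambda\Phi$.

Apply Lemma 4.2, and put $Y_u=\bigcup_{j\in O_u}X_j$ for $u\in U$. These sets are pairwise disjoint. We exhibit one trial for each idle agent. Every plan for an agent of $A^*$ has size at most $k-1<\rho^\ell$, so Lemma B.2 applies to it with $h=\ell$.

*Agents in $A^*$.* If $u\in A^*$, then $Y_u$ is a plan for $u$ by Lemma 4.2(a). So (T4) is not discarded, and its increase is at most $8\beta c(Y_u)+2(r(Y_u)+1)$.

*Other agents.* If $u\notin A^*$, then $O_u=\{j\}$ for an item $j$ that is big for $u$, and $Y_u=X_j$.

If $X_j$ is empty or is a single held item, it frees $\{j\}$. Then (T1) or (T2), respectively, gives a valid state in which $u$ can be matched to $j$. The increase is $0$.

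Otherwise, use (T3) with the agent $a$ from Lemma 4.2(b). By Lemmas 4.2(c) and B.2, this trial is not discarded, and its increase is at most $8\beta c(Y_u)+2r(Y_u)$.

*Averaging.* The increases of these $q'$ trials sum to at most
$$8\beta\,c(X)+2\bigl(|H\cap A^*|+|U\cap A^*|\bigr)\ \le\ 8\beta\Lambda\Phi+2k\ =\ \Phi+2k.$$
The executed trial has at most the average increase. ∎

**Lemma B.4.** *For every correct guess, Algorithm 2 succeeds.*

*Proof.* The agents outside $A^*$ have a matching, so at most $k$ agents are idle after step 1. Every executed trial preserves validity, and so does dissolving a bundle. By Lemma B.3, no round fails. It remains to check step 5.

*The number of phases.* Consider a phase that starts with $q$ idle agents. Every round reduces their number by one and makes at most one seizure. So at most $\lceil q/2\rceil/2$ bundles are dissolved, and the phase ends with at most
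$$q-\tfrac12\lceil q/2\rceil\le\tfrac34q$$
idle agents. The number $P$ of phases therefore satisfies
$$P\le1+\log_{4/3}k\le3\log_2(2k). \tag{6}$$

*The potential.* Let $\Psi=\Phi+2k$, which is initially $2k$. By Lemma B.3, a round with $q'$ idle agents multiplies $\Psi$ by at most $1+1/q'$. Dissolving bundles only decreases $\Psi$. A whole phase therefore multiplies it by at most
$$\prod_{q'=\lfloor q/2\rfloor+1}^{q}\Bigl(1+\frac1{q'}\Bigr)=\frac{q+1}{\lfloor q/2\rfloor+1}\le2.$$
By (6), the final potential is at most $2k\cdot2^P\le2^\kappa$.

*The final bundles.* Let $a$ be light at the end. Since it last became light, it has taken items of total weight at least $\beta$.

By (3), $2^{\lambda L_a}\le\phi_a\le2^\kappa$. So evictions have removed weight at most $\kappa/\lambda=\beta/4$.

Its bundle has not been dissolved, so it suffered at most one seizure per phase. Seizures have therefore removed weight at most $P\delta\le\kappa\delta\le\beta/4$.

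By (2), $v_a(S_a)\ge w_a(S_a)\ge\beta/2$. ∎

### B.4 Proofs of the main results

*Proof of Theorem 1.1.* There is nothing to prove about the value if $\mathrm{OPT}_k=0$, so assume $\mathrm{OPT}_k>0$.

*A good guess.* In an allocation that attains $\mathrm{OPT}_k$, some agent $i$ receives a set of value exactly $\mathrm{OPT}_k$. Let $j$ be the most valuable single item of that set for $i$. By monotonicity and submodularity,
$$v_i(j)\le\mathrm{OPT}_k\le n\,v_i(j).$$
Hence one of the guesses lies in $(\mathrm{OPT}_k/2,\mathrm{OPT}_k]$. Its run succeeds by Lemma B.4, so the returned run has a guess $\theta>\mathrm{OPT}_k/2$.

*The values.* In the original scale, every heavy agent of that run receives an item of value at least
$$\delta\theta>\frac{\mathrm{OPT}_k}{2\max\{256\kappa^2,4\rho\}}.$$
By step 5, every light agent receives a set of value at least
$$\frac{\beta\theta}{2}>\frac{\mathrm{OPT}_k}{256\kappa}.$$
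Since $\kappa=O(\log k)$ and $\rho\le2k^{1/\ell}$, these are the claimed bounds.

*Running time.* This part does not require a correct guess. A call of Build has at most $n$ iterations. Each iteration makes at most $nm$ recursive calls and a polynomial number of value queries and matching computations. A call of depth $\ell$ therefore takes $(n^2m)^\ell\, n^{O(1)}$ operations.

The bound (6) holds for any run that passes step 1. So every run has polynomially many rounds, each with polynomially many trials. There are $O(mn\log n)$ guesses.

Finally, an agent takes each item at most once while it is light. Every penalty is thus a product of at most $n$ rational numbers of the form $1+\lambda w$, and all numbers have polynomial bit length. As $m\le n$, the total time is $n^{O(\ell)}$. ∎

*Proof of Corollary 1.2.* Theorem 1.1 gives every agent the value $\Omega(\mathrm{OPT}_k/(\log^2k+k^{1/\ell}))$.

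For (a), take $k=m$ and $\ell=\lceil1/\epsilon\rceil$. For (b), use the same $\ell$, run the algorithm for every $k\in\{2,\dots,m\}$, and keep the allocation of largest value. For (c), take $k=m$ and $\ell=\lceil\log_2m/\log_2\log_2(2m)\rceil$, so that $m^{1/\ell}\le\log_2(2m)$.

For (d), take $k=m$ and $\ell=\lceil2/\epsilon\rceil$. If $m$ is bounded by a constant depending on $\epsilon$, the ratio is already constant. For larger $m$, the single-item bound $\Omega(\mathrm{OPT}/(\log^2m+m^{\epsilon/2}))$ exceeds $\mathrm{OPT}/m^\epsilon$. By the hypothesis of (d), every heavy agent then receives an item of value at least $\mathrm{OPT}/\log_2m$. Every light agent receives value $\Omega(\mathrm{OPT}/\log m)$ by Theorem 1.1. ∎
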